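\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\eps{{\varepsilon}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\begin{document}

\title{Unit-area triangles in the plane:\\ The exponent $13/6$, and a variation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that any $n$ points in the plane span $O(n^{13/6})$ triangles of unit area. The previous best bound, due to Raz and Sharir~\cite{RS17}, was $O(n^{20/9})$. We also treat rational point sets. If all numerators and denominators are at most $H$ in absolute value, then each positive area occurs $O_\eps(H^\eps n^2)$ times, for every $\eps>0$. This gives the optimal exponent $2$ whenever $H$ is polynomial in $n$.
\end{abstract}

\section{Introduction}

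A problem of Oppenheim from 1967 (see \cite{EP95}) asks for the largest number of triangles of one prescribed positive area whose vertices belong to a set of $n$ points in the plane. The answer does not depend on the area, which is therefore usually taken to be $1$. The best known lower bound, $\Omega(n^2\log\log n)$, comes from a lattice construction of Erd\H{o}s and Purdy~\cite{EP71}, who also gave the first upper bound, $O(n^{5/2})$. The exponent was lowered to $7/3$ by Pach and Sharir~\cite{PS92}, to $44/19$ by Dumitrescu, Sharir and T\'oth~\cite{DST09}, to $9/4+\eps$ by Apfelbaum and Sharir~\cite{AS10}, and to $20/9\approx 2.2222$ by Raz and Sharir~\cite{RS17}. We know of no later improvement.

Here we lower the exponent to $13/6\approx 2.1667$. The new bound holds for all point sets, and it is also smaller than the bounds $O(n^{31/14})$ and $O(n^{37/17}\log^{2/17}n)$ obtained for the special case of convex grids, in the preprint version of \cite{RS17} and in \cite{RSS17}, respectively.

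We start from the same reduction as \cite{RS17}. An ordered pair of points determines an \emph{apex line}, the locus of the points that complete it to a counterclockwise unit-area triangle. Few lines contain many of the given points, so the task is to show that a small set of lines cannot serve as the apex lines of too many pairs. Raz and Sharir do this by counting all coincidences between apex lines, with the help of an incidence theorem for surfaces in $\R^4$. We look only at nearby points and nearby lines. We partition the points and the lines into small classes so that, for every fixed vertex, many pairs of points from a common class have apex lines in a common class. These pairs form a bipartite graph with bounded codegrees, and the Cauchy--Schwarz inequality finishes the count. No incidence theorem in higher dimensions is needed.

Restricting attention to nearby elements is the \emph{proximity} method of Solymosi and Zahl~\cite{SZ24}, who used it for Elekes--Szab\'o problems on sets of real numbers. It is also related to arguments about consecutive differences, such as that of~\cite{RSSS}. Our sets are planar and have no natural order. We replace intervals by the cells of polynomial partitions~\cite{GK15}, refined along their zero sets. The codegree bound is a variant of the key technical proposition of \cite{RS17}. It has a different nondegeneracy condition, and we prove it directly.

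The natural conjecture is that the true answer is $n^{2+o(1)}$. We do not settle it. In Section~\ref{sec:rat} we prove it, by a separate arithmetic argument, for rational points whose numerators and denominators are of polynomial size. This class contains the construction of Erd\H{o}s and Purdy.

\section{Unit-area triangles in arbitrary point sets}\label{sec:main}

\begin{theorem}\label{main}
Every set of $n$ points in $\R^2$ spans $O(n^{13/6})$ triangles of unit area.
\end{theorem}

The only incidence bound that we quote is the following.

\begin{theorem}[{\bf Szemer\'edi and Trotter~\cite{ST83}}]\label{ST}
For any $n$ points in the plane and any $k\ge2$, there are $O(n^2/k^3+n/k)$ lines that contain at least $k$ of the points.
\end{theorem}

\noindent{\bf Proof of Theorem~\ref{main}.}
Let $S$ be the given set. We may assume that $n\ge64$ and, after a rotation, that the points of $S$ have distinct $x$-coordinates. Write $u\wedge v$ for the determinant of two vectors $u,v\in\R^2$. The \emph{apex line} of an ordered pair of distinct points $p,q$ is
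\begin{equation}\label{apex}
\ell(p,q):=\{r\mid (q-p)\wedge(r-p)=2\}=\{r\mid (q-p)\wedge(r-q)=2\}.
\end{equation}
Thus $pqr$ is a counterclockwise triangle of unit area exactly when $r\in\ell(p,q)$. The apex line is parallel to $q-p$, so it is nonvertical for $p,q\in S$. A line that misses a point $z$ has exactly one equation of the form $w\wedge(r-z)=2$. Hence
\begin{equation}\label{determ}
\text{the line $\ell(p,q)$ and either one of $p,q$ determine the other point.}
\end{equation}

Call a pair $(p,q)$ of distinct points of $S$ \emph{light} if the line through $p$ and $q$ contains at most $n^{1/2}$ points of $S$. By Theorem~\ref{ST}, only $O(n^{1/2})$ lines contain more than $n^{1/2}$ points. A triangle is determined by the lines through its sides, so only $O(n^{3/2})$ triangles have no light side. Any other triangle can be labeled $pqr$, counterclockwise, with $(p,q)$ light. The number $U$ of unit-area triangles therefore satisfies
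\begin{equation}\label{eq:U}
U\le O(n^{3/2})+\sum_{(p,q)\ \text{light}}|\ell(p,q)\cap S|.
\end{equation}
Up to this point we have followed \cite{RS17}. The new ingredient is the next estimate.

\begin{prop}\label{prop:M}
Let $L$ be a finite set of nonvertical lines, and let $M$ be the number of light pairs $(p,q)$ with $\ell(p,q)\in L$. Then
$$
M=O\left(n^{7/5}|L|^{2/5}+n^{1/2}|L|+n^{7/4}\right).
$$
\end{prop}

Pairs whose apex line contains fewer than $n^{1/6}$ points of $S$ contribute at most $n^{13/6}$ to \eqref{eq:U}. To handle the others, let $k$ range over the numbers $2^in^{1/6}\le n$, with $i=0,1,\ldots$. Let $L_k$ be the set of nonvertical lines $\ell$ with $k\le|\ell\cap S|<2k$, and let $M_k$ be the number of light pairs whose apex line is in $L_k$. It suffices to show that $\sum_k kM_k=O(n^{13/6})$.

For $k\le n^{5/12}$, Theorem~\ref{ST} gives $|L_k|=O(n^2/k^3)$, and Proposition~\ref{prop:M} then gives
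$$
kM_k=O\left(\frac{n^{11/5}}{k^{1/5}}+\frac{n^{5/2}}{k^2}+n^{7/4}k\right).
$$
Summing the three geometric series over $n^{1/6}\le k\le n^{5/12}$, we get
$$
O\left(n^{11/5-1/30}+n^{5/2-1/3}+n^{7/4+5/12}\right)=O(n^{13/6}).
$$
For $k>n^{5/12}$ we use the bound $M_k\le n|L_k|$, which follows from \eqref{determ}. By Theorem~\ref{ST} we have $kM_k=O(n^3/k^2+n^2)$. These terms add up to $O(n^{3-5/6}+n^2\log n)=O(n^{13/6})$. \qed

\bigskip
\noindent{\bf Proof of Proposition~\ref{prop:M}.}
Represent the line $y=\alpha x+\beta$ by the point $(\alpha,\beta)$, so that $L$ becomes a planar point set. For fixed $p=(a,b)$, equation \eqref{apex} shows that $q\mapsto\ell(p,q)$ is the map
$$
\pi_p(x,y)=\left(\frac{y-b}{x-a},\ \frac{bx-ay+2}{x-a}\right).
$$
By a \emph{projective map} we mean a map $\pi=(e_1/e_0,\,e_2/e_0)$, where $e_0,e_1,e_2$ are linearly independent affine functions on $\R^2$. Such a map is a homeomorphism from $\{e_0\ne0\}$ onto its image. Each $\pi_p$ is projective, because $bx-ay+2=b(x-a)-a(y-b)+2$.

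We need two lemmas, which are proved in the subsections below. The first provides a single pair of partitions that is compatible with all projective maps at once.

\begin{lemma}\label{lem:part}
There is an absolute constant $C$ with the following property. Let $X,Y\subset\R^2$ be finite and nonempty, and let $t\ge1$. Then $X$ and $Y$ can be partitioned into classes, of size at most $\lceil|X|/t\rceil$ and $\lceil|Y|/t\rceil$ respectively, so that the following holds for every projective map $\pi$. The set $X\cap\pi^{-1}(Y)$ splits into at most $Ct$ groups, each of which lies in one class of $X$ and is mapped by $\pi$ into one class of $Y$.
\end{lemma}

The second lemma is the codegree bound.

\begin{lemma}\label{lem:codeg}
Let $(q_1,q_2)\ne(v_1,v_2)$ be two ordered pairs of points, with $q_1\ne q_2$. There are at most four points $p$, not on the line through $q_1$ and $q_2$, for which some point $u\notin\{v_1,v_2\}$ satisfies
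$$
\ell(p,q_1)=\ell(u,v_1)\qquad\text{and}\qquad \ell(p,q_2)=\ell(u,v_2).
$$
\end{lemma}

If $M<2Cn$ there is nothing to prove. Otherwise, apply Lemma~\ref{lem:part} with $X=S$, $Y=L$, and
$$
t:=\frac{M}{2Cn}\ge1 .
$$
Let $\mathcal A$ be the set of ordered pairs of distinct points in a common class of $S$. Let $\mathcal B$ be the set of ordered pairs of distinct lines in a common class of $L$. Since $\lceil z\rceil-1\le z$, we have
\begin{equation}\label{eq:AB}
|\mathcal A|\le n^2/t\qquad\text{and}\qquad|\mathcal B|\le|L|^2/t .
\end{equation}

Call a triple $(p,q_1,q_2)\in S^3$ \emph{close} if $(p,q_1)$ and $(p,q_2)$ are light, $(q_1,q_2)\in\mathcal A$, and $(\ell(p,q_1),\ell(p,q_2))\in\mathcal B$. For $p\in S$, let $S_p$ be the set of all $q$ such that $(p,q)$ is light and $\ell(p,q)\in L$. Then $S_p\subset S\cap\pi_p^{-1}(L)$, so Lemma~\ref{lem:part} splits $S_p$ into at most $Ct$ groups. A group with $s$ elements gives $s(s-1)\ge s-1$ close triples. Hence the number of close triples is at least
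$$
\sum_{p\in S}\big(|S_p|-Ct\big)=M-Cnt=M/2 .
$$

If a close triple is collinear, then the line through $q_1$ and $q_2$ contains at most $n^{1/2}$ points of $S$, because $(p,q_1)$ is light. The number of collinear close triples is thus at most
$$
n^{1/2}|\mathcal A|\le 2Cn^{7/2}/M .
$$
If the right-hand side exceeds $M/4$, then $M=O(n^{7/4})$ and we are done. We may therefore assume that the number $I$ of non-collinear close triples is at least $M/4$.

Form a bipartite graph with parts $\mathcal A$ and $\mathcal B$, in which each non-collinear close triple joins $(q_1,q_2)$ to $(\ell(p,q_1),\ell(p,q_2))$. By \eqref{determ}, distinct triples give distinct edges, so the graph has $I$ edges. By Lemma~\ref{lem:codeg}, two distinct vertices of $\mathcal A$ have at most four common neighbors. Writing $d(\lambda)$ for the degree of $\lambda\in\mathcal B$, we get $\sum_\lambda d(\lambda)(d(\lambda)-1)\le4|\mathcal A|^2$. The Cauchy--Schwarz inequality now gives
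$$
I^2\le|\mathcal B|\sum_{\lambda\in\mathcal B}d(\lambda)^2\le|\mathcal B|\left(I+4|\mathcal A|^2\right),
$$
so that $I\le|\mathcal B|+2|\mathcal A||\mathcal B|^{1/2}$. Substituting \eqref{eq:AB} and the value of $t$, we obtain
$$
\frac M4\le\frac{|L|^2}{t}+\frac{2n^2|L|}{t^{3/2}}
=O\left(\frac{n|L|^2}{M}+\frac{n^{7/2}|L|}{M^{3/2}}\right).
$$
According to which term is larger, either $M=O(n^{1/2}|L|)$ or $M=O(n^{7/5}|L|^{2/5})$. \qed

\subsection{Proof of Lemma~\ref{lem:part}}

We use two standard results.

\begin{theorem}[{\bf Guth and Katz~\cite{GK15}}]\label{GK}
For every finite $X\subset\R^2$ and every $t\ge1$, there is a nonzero real polynomial $f$ of degree $O(t^{1/2})$ such that each connected component of $\{f\ne0\}$ contains at most $|X|/t$ points of $X$.
\end{theorem}

\begin{theorem}[{\bf Pollack and Roy~\cite{PR93}}]\label{PR}
Given a constant number of real bivariate polynomials of degree at most $D$, where $D\ge1$, partition $\R^2$ according to their signs (positive, negative, or zero). The parts have $O(D^2)$ connected components in total.
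\end{theorem}

\paragraph{The partitions.}
Take $f$ as in Theorem~\ref{GK}. We may assume that $f$ is nonconstant and square-free. Choose a direction in which the top-degree homogeneous part of $f$ does not vanish, and let $f'$ be the derivative of $f$ in this direction. Every irreducible factor of $f$ has a nonzero derivative in this direction, so $f$ and $f'$ are coprime. The plane is then divided into pieces of three kinds.
\begin{itemize}
\item The \emph{faces} are the components of $\{f\ne0\}$.
\item The \emph{vertices} are the points of $\{f=f'=0\}$. There are finitely many, by B\'ezout's theorem.
\item The \emph{arcs} are the components of $\{f=0,\ f'\ne0\}$.
\end{itemize}
By the implicit function theorem, an arc is a connected one-dimensional manifold, and projection along the chosen direction maps it to $\R$ by a local homeomorphism. It cannot be a closed curve, so it is homeomorphic to an open interval.

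The points of $X$ in any one face form a class, and a point of $X$ at a vertex forms a class by itself. On each arc, list the points of $X$ in order and divide them into consecutive classes of size $\lceil|X|/t\rceil$, the last of which may be smaller. Between every two successive classes on an arc, mark one point of the arc that is not in $X$. Each marked point follows a class of full size, so the set $V_X$ of marked points has at most $t$ elements.

Apply the same construction to $Y$, obtaining polynomials $g,g'$ and a set $V_Y$ of at most $t$ marked points. All classes have the required sizes.

\paragraph{The groups.}
Fix a projective map $\pi=(e_1/e_0,e_2/e_0)$. The five polynomials
$$
e_0,\qquad f,\qquad f',\qquad e_0^{\deg g}\cdot(g\circ\pi),\qquad e_0^{\deg g}\cdot(g'\circ\pi)
$$
have degree $O(t^{1/2})$. By Theorem~\ref{PR}, they divide $\{e_0\ne0\}$ into $O(t)$ disjoint connected sets $\Omega$, on each of which all five have constant sign. Each $\Omega$ lies in a single face, arc or vertex of $f$. Likewise, $\pi(\Omega)$ lies in a single face, arc or vertex of $g$.

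Now delete the points of $V:=V_X\cup\pi^{-1}(V_Y)$. There are at most $2t$ of them, since $\pi$ is injective. If $\Omega$ meets $V$, then $\Omega$ or its homeomorphic image $\pi(\Omega)$ is a connected subset of an arc. In that case $\Omega$ is homeomorphic to an interval or is a single point. Hence, in all cases, $\Omega\setminus V$ has at most $1+|\Omega\cap V|$ components. Altogether we obtain $O(t)$ connected sets.

These sets cover $X\cap\pi^{-1}(Y)$, because $V_X$ misses $X$ and $V_Y$ misses $Y$. Each of them lies in one face, arc or vertex of $f$ and avoids $V_X$, so it meets at most one class of $X$. For the same reason, its image meets at most one class of $Y$. Their intersections with $X\cap\pi^{-1}(Y)$ are the desired groups. \qed

\subsection{Proof of Lemma~\ref{lem:codeg}}

The vectors
$$
e:=q_2-q_1\ne0,\qquad h:=v_2-v_1,\qquad \delta_i:=v_i-q_i\quad(i=1,2)
$$
depend only on the two given pairs, and they satisfy $\delta_2=\delta_1+h-e$. Let $p,u$ be as in the lemma, and put $w_i:=q_i-p$. Then $w_2=w_1+e$, and the assumption on $p$ says that $w_1\wedge e\ne0$.

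Since $\ell(p,q_i)=\ell(u,v_i)$, we have $v_i-u=s_iw_i$ for some $s_i\ne0$. By \eqref{apex}, a point $r$ of the common line satisfies $w_i\wedge(r-q_i)=2$ and $w_i\wedge(r-v_i)=2/s_i$. Subtracting, we get
\begin{equation}\label{eq:w}
w_i\wedge\delta_i=2-2/s_i\qquad(i=1,2).
\end{equation}
Moreover, $h=s_2w_2-s_1w_1$, which can be written in the two forms
\begin{equation}\label{eq:h}
(s_2-s_1)w_1=h-s_2e,\qquad (s_2-s_1)w_2=h-s_1e .
\end{equation}

\paragraph{Solutions with $s_1=s_2$.}
Denote the common value by $s$. By \eqref{eq:h} we have $h=se$, so $s$ is determined by the given pairs, and $\delta_2=\delta_1+(s-1)e$. The difference of the two equations \eqref{eq:w} is
\begin{equation}\label{eq:equal}
(s-1)\,w_1\wedge e+e\wedge\delta_1=0 .
\end{equation}
Suppose that $s=1$. Then $e\wedge\delta_1=0$ and $w_1\wedge\delta_1=0$. As $e$ and $w_1$ are independent, this forces $\delta_1=\delta_2=0$, whereas the two pairs are distinct. Hence $s\ne1$, and \eqref{eq:equal} shows that $e\wedge\delta_1\ne0$. Equations \eqref{eq:w} and \eqref{eq:equal} prescribe both $w_1\wedge\delta_1$ and $w_1\wedge e$, so they determine $w_1$. This case gives at most one point $p$.

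\paragraph{Solutions with $s_1\ne s_2$.}
Write $s_1=s$ and $s_2=\sigma s$, with $\sigma\ne0,1$, and put
$$
a:=e\wedge\delta_1,\qquad b:=h\wedge\delta_1,\qquad c:=e\wedge h .
$$
Then $e\wedge\delta_2=a+c$ and $h\wedge\delta_2=b+c$. Take the wedge product of the $i$th equation in \eqref{eq:h} with $\delta_i$, and use \eqref{eq:w}. After rearranging, we get
\begin{equation}\label{eq:sys}
\begin{aligned}
s\,\big[\sigma a+2(\sigma-1)\big]&=\big[b+2(\sigma-1)\big],\\
s\,\big[a+c+2(\sigma-1)\big]&=\big[b+c+2(1-1/\sigma)\big].
\end{aligned}
\end{equation}
Eliminating $s$ and multiplying by $\sigma$ yields
$$
\sigma\big[b+2(\sigma-1)\big]\big[a+c+2(\sigma-1)\big]
=\big[\sigma a+2(\sigma-1)\big]\big[\sigma(b+c)+2(\sigma-1)\big].
$$
The left-hand side is a cubic in $\sigma$ with leading coefficient $4$, and the right-hand side has degree at most two. So $\sigma$ takes at most three values.

For each of these values, \eqref{eq:sys} has at most one solution $s$, unless all four of its brackets vanish. If they all vanish, then
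$$
a=b+c=-2(1-1/\sigma)\qquad\text{and}\qquad b=a+c=-2(\sigma-1).
$$
It follows that $c=0$ and $a=b$. Hence $\sigma-1=1-1/\sigma$, that is, $\sigma=1$, which is excluded. Thus there are at most three pairs $(s_1,s_2)$, and each determines $w_1$, and so $p$, by \eqref{eq:h}.

The two cases together give at most four points. This proves Lemma~\ref{lem:codeg}, and completes the proofs of Proposition~\ref{prop:M} and Theorem~\ref{main}. \qed

\section{Equal-area triangles spanned by rational points}\label{sec:rat}

In this section the area is arbitrary, because rescaling need not preserve rationality.

\begin{theorem}\label{rat}
Let $H\ge2$, and let $S$ be a set of $n$ points of the form $(x/z,y/z)$, where $x,y,z$ are integers with $|x|,|y|\le H$ and $1\le z\le H$. For every $\eps>0$, the number of triangles of any one positive area spanned by $S$ is $O_\eps(H^\eps n^2)$.
\end{theorem}

Allowing the two coordinates to have different denominators only replaces $H$ by $H^2$. For $H=n^{O(1)}$ the bound is $n^{2+o(1)}$, and the construction of \cite{EP71} shows that the exponent is optimal. Triangles of \emph{minimum} area can be counted by charging each one to its longest side~\cite{DST09}. We also charge each triangle to a side, but the choice takes into account the $p$-adic lengths of the sides as well as the real ones.

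\medskip
\noindent{\bf Proof.}
Represent each $p\in S$ by the primitive integer vector $P=z_p(p,1)\in\Z^3$, where $1\le z_p\le H$, and use the letters $Q,R$ in the same way for points $q,r$. Write twice the given area as $a/b$, in lowest terms. If this area occurs at all, then $1\le a\le6H^3$ and $1\le b\le H^3$. For $p\ne q$, define the nonzero integer vector
$$
F(p,q):=b\,(P\times Q)-a\,z_pz_q\,(0,0,1).
$$
Then $pqr$ is a counterclockwise triangle of the given area exactly when $F(p,q)\cdot R=0$.

Suppose that a prime $\nu\nmid ab$ divides all coordinates of $F(p,q)$. Since $F(p,q)\cdot P=-az_p^2z_q$, it divides $z_pz_q$, and hence it divides $P\times Q$. So $P$ and $Q$ are nonzero and proportional modulo $\nu$, and $\nu$ divides both $z_p$ and $z_q$.

Below, $\nu$ ranges over the primes and $\infty$. We write $|\cdot|_\nu$ for the usual absolute values on $\Q$, which satisfy $\prod_\nu|\tau|_\nu=1$ for $\tau\ne0$, and $\|\cdot\|_\nu$ for the corresponding maximum norms on $\Q^2$.

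\paragraph{Choosing a side.}
Given a triangle $pqr$ of the prescribed area, let $B$ consist of $\infty$, the primes dividing $ab$, and the primes dividing at least two of $z_p,z_q,z_r$. This set does not depend on the labeling of the vertices. Put
$$
m_\nu:=\min\{\|r-p\|_\nu,\|r-q\|_\nu\},\qquad
\rho(p,q;r):=\prod_{\nu\in B}\frac{|z_r|_\nu^2}{|z_pz_q|_\nu}\cdot\frac{m_\nu}{\|p-q\|_\nu}.
$$
Multiply the values of $\rho$ for the three cyclic labelings. The factors involving $z_p,z_q,z_r$ cancel. If the $\nu$-lengths of the sides are $\lambda_1\le\lambda_2\le\lambda_3$, then the remaining factors at $\nu$ have product $\lambda_1/\lambda_3\le1$. So some counterclockwise labeling has $\rho(p,q;r)\le1$, and we charge the triangle to that pair $(p,q)$. It remains to show that each pair is charged $O_\eps(H^\eps)$ times.

\paragraph{There are few types of apexes.}
Fix $(p,q)$. The \emph{type} of the third vertex $r$ of a triangle charged to $(p,q)$ consists of the following data:
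\begin{itemize}
\item[(i)] the set $B$, and the values $|z_r|_\nu$, $\|r-p\|_\nu$, $\|r-q\|_\nu$ for the primes $\nu\in B$;
\item[(ii)] the integers $\lfloor\log_2z_r\rfloor$ and $j:=\lfloor\log_2m_\infty\rfloor$, and the half-open square of the grid $2^{j-1}\Z^2$ that contains $r$.
\end{itemize}
We have $H^{-2}\le m_\infty\le2H$, and $r$ is within distance $2^{j+1}$ of $p$ or of $q$ in the maximum norm. So there are $O(\log^2H)$ possibilities for (ii).

All primes in $B$ divide the fixed number $N:=abz_pz_q\le6H^8$. Call a positive integer an \emph{$N$-number} if all its prime factors divide $N$. For any $\eta>0$, the number of $N$-numbers up to $T$ is at most
$$
T^\eta\prod_{\nu\mid N}(1-\nu^{-\eta})^{-1}=O_\eta\big((TN)^\eta\big),
$$
because $(1-\nu^{-\eta})^{-1}\le\nu^\eta$ for all large primes $\nu$. The data in (i) are determined by four $N$-numbers of size $H^{O(1)}$. One is the product of the primes in $B$. The other three are the largest $N$-numbers dividing $z_r$ and the nonzero integer vectors $z_pz_r(r-p)$ and $z_qz_r(r-q)$, respectively. Taking $\eta$ to be a small multiple of $\eps$, we find that there are $O_\eps(H^\eps)$ types.

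\paragraph{Each type occurs at most once.}
Suppose that $r\ne r'$ have the same type. The vectors $R$ and $R'$ are independent and orthogonal to $F(p,q)$, so $R\times R'=\tau F(p,q)$ for some nonzero $\tau\in\Q$. As shown above, a prime $\nu\notin B$ does not divide all coordinates of $F(p,q)$. Hence $|\tau|_\nu\le1$ for such primes. For every $\nu$, comparing the first two coordinates gives
$$
|\tau|_\nu=\frac{|z_rz_{r'}|_\nu}{|b|_\nu\,|z_pz_q|_\nu}\cdot\frac{\|r-r'\|_\nu}{\|p-q\|_\nu}.
$$
For a prime $\nu\in B$, part (i) of the type and the ultrametric inequality give $|z_{r'}|_\nu=|z_r|_\nu$ and $\|r-r'\|_\nu\le m_\nu$. Part (ii) gives $z_{r'}<2z_r$ and $\|r-r'\|_\infty\le2^{j-1}\le m_\infty/2$. Finally, $\prod_{\nu\in B}|b|_\nu=1$, since $B$ contains $\infty$ and all prime factors of $b$. Therefore
$$
1=\prod_\nu|\tau|_\nu\le\prod_{\nu\in B}|\tau|_\nu<\rho(p,q;r)\le1,
$$
a contradiction. Each of the fewer than $n^2$ pairs is thus charged $O_\eps(H^\eps)$ times. \qed

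\end{document}
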